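\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{Cone}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Aopp}{\mathcal{A}^{\mathrm{opp}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prps}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
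\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}

\title[Moduli spaces and symmetric powers of K3 categories]{$\PP$-functors between moduli spaces and \\ symmetric powers of K3 categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\A$ be a K3 category, such as the Kuznetsov component of a cubic fourfold, and let $M$ be a moduli space of objects of $\A$ which is of $K3^{[n]}$-type. For each $k$ the universal family gives adjoint functors between $\Sym^k\A$ and a twisted derived category of $M$. We determine when they are $\PP$-functors: the functor from $\Sym^k\A$ is a $\PP^{n-k}$-functor if and only if $2k\leq n+1$, and its adjoint is a $\PP^{k-n}$-functor if and only if $k\geq 2n-1$. The case $k=1$ is the noncommutative form of a conjecture of Addington. We deduce it, for any $2$-Calabi--Yau category, from the Cayley--Hamilton identity for an Atiyah class. For $n\leq5$ we modify the functor with $k=n$ into an equivalence. Thus a twisted derived category of every Lehn--Lehn--Sorger--van Straten eightfold is the fourth symmetric power of the Kuznetsov component.
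\end{abstract}

\maketitle

\section{Introduction}

Spherical functors \cite{AL17} and $\PP$-functors \cite{Add}, \cite{Cau}, \cite{AL19} were introduced to produce autoequivalences out of adjunctions. One asks the monad $RF$ of a functor $F$ to have a prescribed shape, and obtains an autoequivalence as the convolution of a short complex built from $FR$. The foundations are in place: Anno and Logvinenko lifted adjunctions to DG-bimodules and constructed the twisted complexes involved \cite{AL21}. The difficulty which remains is to compute the monad in examples.

The motivating example is the functor $F\colon D(S)\to D(M)$ given by the universal sheaf on a $2n$-dimensional moduli space $M$ of stable sheaves on a K3 surface $S$. For $n=1$ it is Mukai's equivalence \cite{Muk}. For $M=S^{[n]}$, Addington \cite{Add} and Markman and Mehrotra \cite{MM} showed that
$$RF\simeq\id\oplus[-2]\oplus\dots\oplus[2-2n],$$
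and Addington conjectured that $F$ is a $\PP^{n-1}$-functor for every $M$. This was proved for certain moduli of torsion sheaves in \cite{ADM}, and in further cases, under additional hypotheses, in \cite{MM}. Meachan treated generalised Kummer varieties \cite{Mea}. Addington also found a noncommutative instance, in which $D(S)$ is replaced by the Kuznetsov component of a cubic fourfold and $M$ is its variety of lines. A seemingly unrelated example is due to Krug \cite{Kru}: the small diagonal gives a $\PP^{k-1}$-functor from $D(S)$ to $\Sym^kD(S)\simeq D(S^{[k]})$.

In this paper we show that the examples of Addington and Krug lie on the two edges of one family of functors. This family exists for any moduli space in any $2$-Calabi--Yau category.

\begin{defn*}[Definition \ref{defn-moduli}]
Let $\A$ be a smooth and proper $2$-Calabi--Yau DG-category. A \emph{compact moduli space} in $\A$ is a connected smooth projective variety $M$ of positive dimension, a Brauer class $\alpha$ on it, and a functor $R\colon D(M,\alpha)\to\A$ such that the objects $U_m=R(\cO_m)$ satisfy:
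\begin{itemize}
\item $\Ext^{<0}(U_m,U_{m'})=0$, and $\Hom(U_m,U_{m'})$ is $\CC$ for $m=m'$ and $0$ otherwise.
\item The Kodaira--Spencer map $T_mM\to\Ext^1(U_m,U_m)$ is bijective.
\end{itemize}
\end{defn*}

Write $\dim M=2n$ and let $F$ be the left adjoint of $R$. For each $k$ there are adjoint \emph{tautological functors}
$$F_k\colon\Sym^k\A\to D(M,\alpha^k),\qquad G_k\colon D(M,\alpha^k)\to\Sym^k\A.$$
The first sends the symmetrisation of $A_1\boxtimes\dots\boxtimes A_k$ to $FA_1\otimes\dots\otimes FA_k$. The second sends $\cO_m$ to $U_m^{\boxtimes k}$. We call $\A$ a \emph{K3 category} if it has the Hochschild homology of a K3 surface. All our $\PP$-functors are split and have $H=[-2]$, cf.~\S\ref{section-P}. Our main result is:

\begin{theorem}[cf.~Theorems \ref{theorem-large} and \ref{theorem-small}]
\label{theorem-intro-main}
Let $\A$ be a K3 category and let $M$ be a compact moduli space in $\A$ which is of $K3^{[n]}$-type.
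\begin{enumerate}
\item For $k\leq n$, the functor $F_k$ is a $\PP^{n-k}$-functor if and only if $2k\leq n+1$.
\item For $k\geq n$, the functor $G_k$ is a $\PP^{k-n}$-functor if and only if $k\geq 2n-1$.
\end{enumerate}
\end{theorem}

This applies to the moduli spaces of stable objects, for primitive Mukai vectors and generic stability conditions, on all projective K3 surfaces and in the Kuznetsov components of all cubic and Gushel--Mukai fourfolds. Addington's conjecture is the case $k=1$, $\A=D(S)$. Krug's theorem for K3 surfaces is the case $n=1$.

For $k=n\geq2$ the two categories have the same dimension, but $G_n$ is not an equivalence. In low dimensions we can correct it:

\begin{theorem}[cf.~Theorem \ref{theorem-equivalence}]
\label{theorem-intro-equivalence}
If moreover $n\leq5$, then $D(M,\alpha^n)\simeq\Sym^n\A$.
\end{theorem}

For the variety of lines on a cubic fourfold this is a theorem of Kemboi and Segal \cite{KS}. Related equivalences were obtained via hyperholomorphic bundles in \cite{Zha} and via Lagrangian fibrations in \cite{HS}. Our construction needs no genericity and no condition on the Mukai lattice. We expect Theorem \ref{theorem-intro-equivalence} to hold for all $n$, but we do not prove this.

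Both theorems rest on the case $k=1$, which we prove with no K3 hypothesis:

\begin{theorem}[cf.~Theorem \ref{theorem-universal}]
\label{theorem-intro-universal}
Let $M$ be a compact moduli space in a connected smooth and proper $2$-Calabi--Yau category. Then $RF\simeq\id\otimes W$ for a graded quotient algebra $W$ of $H^*(M,\cO_M)$. If $M$ is irreducible holomorphic symplectic, then $F$ is a $\PP^{n-1}$-functor.
\end{theorem}

We never compute $RF$ directly. Instead we use the $2$-categorical adjunctions of \cite{AL21} to rotate its identity morphism into the composition $FR\to\id\to FL$. This is a morphism of kernels on $M\times M$, and up to a scalar it is the only one which vanishes away from the diagonal. The Cayley--Hamilton identity for the bundle $\Ext^1(U_m,U_{m'})$ produces another such morphism. Comparing the two and rotating back, we find that the identity of $RF$ factors through shifts of $\id$. This is a categorical form of the method by which Ellingsrud and Str{\o}mme \cite{ES} and Markman \cite{Mar} generate the cohomology of a moduli space from its diagonal. Markman's formula for the class of the diagonal is an essential input.

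For other $k$ we are guided by a curve $C$ of genus $n$. The algebra $\Ext^*(U_m,U_m)$ is $H^*(C)$, and $G_k$ acts on $\Ext^*(\cO_m,\cO_m)$ as the pullback along the Abel--Jacobi map $C^{(k)}\to\operatorname{Pic}^kC$. For general $C$ this map is an embedding exactly when $2k\leq n+1$, and a projective bundle exactly when $k\geq2n-1$. The duality between the degrees $k$ and $2n-2-k$ gives us a nil-Hecke relation (Prop.~\ref{prps-nilhecke}). The way we use it is modelled on categorical $\mathfrak{sl}_2$-actions \cite{CR}, \cite{Lau}, and the equivalence in Theorem \ref{theorem-intro-equivalence} is a two-term Rickard complex. No results about such actions are needed.

\subsection{The layout of the paper}
In \S\ref{section-preliminaries} we collect what we need on adjunctions, $\PP$-functors and symmetric powers. In \S\ref{section-moduli} we study the kernel of $FR$ and its symmetric powers. Theorems \ref{theorem-intro-universal}, \ref{theorem-intro-main} and \ref{theorem-intro-equivalence} are proved in \S\ref{section-universal}, \S\ref{section-tautological} and \S\ref{section-equivalence}, respectively. In \S\ref{section-examples} we give the geometric applications.

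\section{Preliminaries}
\label{section-preliminaries}

We work over $\CC$. By a category we mean a smooth and proper DG-category, identified with its category of perfect modules. A functor is a perfect bimodule, and morphisms of functors are taken in the derived category of bimodules. For a smooth projective variety $M$ we write $D(M,\alpha)$ for its bounded derived category of $\alpha$-twisted coherent sheaves. Functors between these are Fourier--Mukai kernels \cite{Toe}; the first factor of a product is always the source. We represent $\alpha$ by a cocycle with values in roots of unity. Then twisted complexes have Atiyah classes and rational Chern classes with the usual properties.

\subsection{Adjunctions}
\label{section-adjunctions}

By \cite[Theorem 1.1 and \S4.2]{AL21} any functor $F\colon\cC\to\cD$ has a left adjoint $L$ and a right adjoint $R$ in the bicategory of bimodules. We write $\varepsilon\colon FR\to\id$ for the counit and $\eta\colon\id\to FL$ for the unit. The functors $\cC\to\cD$ form a Krull--Schmidt category with finite-dimensional spaces $\Hom^*$. If $\cC$ and $\cD$ are Calabi--Yau of dimensions $c$ and $d$, then this category is Calabi--Yau of dimension $c+d$ and $L\simeq R[d-c]$.

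The algebras $\HH^*(\cC)=\End^*(\id_\cC)$ and $\HH^*(\cD)$ map to the graded centre of $\End^*(F)$. Passing to adjoints identifies $\End^*(F)$ with the opposite algebra of $\End^*(R)$, compatibly with these maps. For $f\in\End^*(F)$ and $g\in\Hom^*(R,L)$ write
$$u_f\colon\id\to RF\xrightarrow{Rf}RF,\qquad t_g\colon RF\xrightarrow{gF}LF\to\id.$$
The map $f\mapsto u_f$ is an isomorphism $\End^*(F)\simeq\Hom^*(\id,RF)$.

\begin{lemma}[Rotation Lemma]
\label{lemma-rotation}
Let $F_i\colon\cC_i\to\cD$ for $i=1,2$ be functors with adjoints $L_i$ and $R_i$. The map
$$\rot\colon\End^*(R_1F_2)\to\Hom^*(F_1R_1,F_2L_2),\qquad\phi\mapsto\varepsilon F_2L_2\circ F_1\phi L_2\circ F_1R_1\eta,$$
is bijective and has the following properties:
\begin{enumerate}
\item $\rot(1)=\eta\circ\varepsilon$.
\item For even classes $b_i\in\HH^*(\cC_i)$ we have $\rot(b_1\phi)=\rot(\phi)\circ F_1b_1R_1$ and $\rot(b_2\phi)=F_2b_2L_2\circ\rot(\phi)$.
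\item Let $\cD=D(M,\alpha)$, let $z\in H^{\mathrm{even}}(M,\cO_M)$, and write $z$ also for $R_1zF_2$. Then $\rot(z\phi)=p_2^*z\cdot\rot(\phi)$ and $\rot(\phi z)=p_1^*z\cdot\rot(\phi)$.
\item If $F_1=F_2=F$, then $\rot(u_f\circ t_g)=\pm fL\circ Fg$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map is the composition of the adjunction isomorphisms
$$\Hom^*(R_1F_2,R_1F_2)\simeq\Hom^*(F_1R_1F_2,F_2)\simeq\Hom^*(F_1R_1,F_2L_2).$$
Properties (1)--(3) follow from the interchange law, and (4) from the triangle identities.
\end{proof}

We say that $\cC$ is \emph{connected} if $\HH^0(\cC)$ is local. Then $\HH^*(\cC)$ is a graded local algebra, and we denote its maximal ideal by $\mm$. Call an endofunctor $T$ of such $\cC$ \emph{scalar} if it is a direct summand of a finite direct sum of shifts of $\id$. By the Krull--Schmidt property $T$ is then itself a sum of shifts of $\id$, so $\Hom^*(\id,T)$ is free over $\HH^*(\cC)$. A morphism of scalar functors is invertible if and only if it is so on $\Hom^*(\id,-)$.

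\subsection{$\PP$-functors}
\label{section-P}

We say that $F$ is a \emph{$\PP^r$-functor} if $L\simeq R[2r]$ and for some $x\in\End^2(F)$ the map
$$(u_1,u_x,\dots,u_{x^r})\colon\id\oplus\id[-2]\oplus\dots\oplus\id[-2r]\to RF$$
is an isomorphism. The monad multiplies $u_x$ and $u_{x^i}$ to $u_{x^{i+1}}$. Hence $F$ is a $\PP^r$-functor in the sense of \cite{Add} with $H=[-2]$. For $r\geq1$ its $\PP$-twist
\begin{equation}
\label{eqn-twist}
\cone\bigl(\cone(FR[-2]\to FR)\to\id\bigr)
\end{equation}
is an autoequivalence \cite[Theorem 3]{Add}; see \cite{AL19} for the DG-enhanced setting. The condition $L\simeq R[2r]$ is automatic for Calabi--Yau categories whose dimensions differ by $2r$, as they always do below.

\subsection{Symmetric powers}
\label{section-sym}

Let $\A$ be $2$-Calabi--Yau. The category $\Sym^k\A$ is that of $S_k$-equivariant objects of $\A^{\otimes k}$ \cite{GK}. It is Calabi--Yau of dimension $2k$, since the $k$-th tensor power of an isomorphism of even degree is $S_k$-invariant. An even class $b\in\HH^*(\A)$ gives two classes in $\HH^*(\Sym^k\A)$, namely $b^{\otimes k}$ and
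$$b_k=\sum 1\otimes\dots\otimes b\otimes\dots\otimes1.$$

Let $\A$ be a K3 category, that is, $\HH_*(\A)\simeq\CC[2]\oplus\CC^{22}\oplus\CC[-2]$. By \cite{ABL}, \cite{Nor} we have
$$\HH_*(\Sym^k\A)\simeq\bigoplus_{a_1+2a_2+\dots=k}\ \bigotimes_i\Sym^{a_i}\HH_*(\A).$$
Hence $\HH^*(\Sym^k\A)\simeq\HH_{2k-*}(\Sym^k\A)$ lies in degrees $0,\dots,4k$ and is one-dimensional in degrees $0$ and $4k$. By Serre duality the product into degree $4k$ is a perfect pairing. Its total dimension is $e(k)$, where
$$\sum_ke(k)q^k=\prod_{m\geq1}(1-q^m)^{-24}.$$
We set $e(k)=0$ for $k<0$.

\subsection{Symmetric products of a curve}
\label{section-curves}

Let $C$ be a smooth projective curve of genus $n\geq1$ and let $T=H^1(C,\CC)$. Set $A_k=H^*(C^{(k)},\CC)=(H^*(C,\CC)^{\otimes k})^{S_k}$. Let $\xi\in A_k^2$ be the sum of the pullbacks of the point class from the $k$ factors. The Abel--Jacobi pullback $\Lambda^*T\to A_k$ is the algebra map which sends $t\in T$ to the sum of its $k$ pullbacks. We use the following classical facts \cite{Mac}:
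\begin{itemize}
\item[(C1)] $A_k$ is generated by $T$ and $\xi$.
\item[(C2)] For $k\geq2n-1$ the Abel--Jacobi map is a $\PP^{k-n}$-bundle, and $1,\xi,\dots,\xi^{k-n}$ is a basis of $A_k$ over $\Lambda^*T$.
\item[(C3)] $\Lambda^*T\to A_n$ is injective, and for $n\geq2$ we have $\dim A_n=\dim A_{n-2}+\dim\Lambda^*T$.
\item[(C4)] For $k\geq1$ we have $\xi^k\neq0$ and $\xi^{k-1}\phi=\sigma(\phi)\xi^k$ for $\phi\in\Lambda^2T$, where $\sigma$ is the intersection form.
\end{itemize}

\section{Moduli spaces in $2$-Calabi--Yau categories}
\label{section-moduli}

From now on $\A$ is a connected $2$-Calabi--Yau category.

\begin{defn}
\label{defn-moduli}
A \emph{compact moduli space} in $\A$ is a connected smooth projective variety $M$ of positive dimension with a Brauer class $\alpha$ and a functor $R\colon D(M,\alpha)\to\A$ such that, writing $U_m=R(\cO_m)$, the map
\begin{equation}
\label{eqn-R-on-points}
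R\colon\Ext^i(\cO_m,\cO_{m'})\to\Ext^i(U_m,U_{m'})
\end{equation}
is bijective for $i\leq0$ and all $m,m'\in M$, and for $i=1$ and $m=m'$.
\end{defn}

Fix such $M$ and let $F$ be the left adjoint of $R$. By Serre duality the product $\Ext^1(U_m,U_m)^{\otimes2}\to\Ext^2(U_m,U_m)\simeq\CC$ is non-degenerate. It is alternating since $\Ext^*(\cO_m,\cO_m)=\Lambda^*T_mM$. Thus $\dim M=2n$ is even, and $\Ext^*(U_m,U_m)$ is isomorphic as an algebra to the cohomology of a curve of genus $n$. We set
$$N=2n-2,\qquad X=M\times M,\qquad X^\circ=X\setminus\Delta.$$

\subsection{The kernel of $FR$}

Let $\K\in D(X,\alpha^{-1}\boxtimes\alpha)$ be the kernel of $FR$ and let $V=\K[-1]$. The following is well known for sheaves on K3 surfaces \cite{Mar}.

\begin{prps}
\label{prps-kernel}
\begin{enumerate}
\item $\K$ has Tor-amplitude in $[-2,0]$, and $\varepsilon$ induces $\cH^0(\K)\simeq\cO_\Delta$. The restriction of $V$ to $X^\circ$ is a vector bundle of rank $N$.
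\item $V^\vee$ is the pullback of $V$ by the transposition of the factors.
\item The cohomology sheaves of $\Delta^*\K$ in degrees $0,-1,-2$ are $\cO_M$, $\Omega_M$, $\cO_M$. The variety $M$ carries a symplectic form $\sigma$.
\item Some element of $\End^2(R)$ is non-zero on every $U_m$.
\end{enumerate}
\end{prps}
\begin{proof}
(1): The derived fibre of $\K$ at $(m,m')$ is dual to $\Hom^*(FR\cO_m,\cO_{m'})=\Ext^*(U_m,U_{m'})$, and the fibre of $\varepsilon$ is dual to \eqref{eqn-R-on-points}. By Serre duality this space lies in degrees $0,1,2$, and in degree $1$ alone if $m\neq m'$. Its Euler characteristic is constant, so equals $2-2n$. Finally, all the fibres of $\cone(\varepsilon)$ lie in degrees $\leq-2$, so $\cH^0(\varepsilon)$ is an isomorphism.

(2): The left adjoint of $FR$ is $FL$. Its kernel is the transpose of $\K^\vee$ tensored with $p_1^*K_M[2n]$. On the other hand, $L\simeq R(-\otimes K_M)[2n-2]$. So this kernel is also $\K\otimes p_1^*K_M[2n-2]$.

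(3): The fibres of $\Delta^*\K$ have constant dimensions, so its cohomology sheaves are locally free and commute with base change. In degrees $0$ and $-1$ the map $\varepsilon$ identifies them with those of $\Delta^*\cO_\Delta$. By (2) the sheaf in degree $-2$ is dual to the one in degree $0$. The map $\cH^{-2}(\Delta^*\varepsilon)\colon\cO_M\to\Omega^2_M$ is a $2$-form $\sigma$. Its value at $m$ is the non-degenerate product on $\Ext^1(U_m,U_m)$.

(4): Contract the square of the universal Atiyah class $\cO_\Delta\to\Delta_*\Omega_M[1]$ with the bivector $\sigma^{-1}$. This gives $h\in\HH^2(D(M,\alpha))$, which acts on $\cO_m$ by a non-zero multiple of $\sigma_m^{-1}\in\Lambda^2T_mM$. Since $\sigma(\sigma^{-1})\neq0$, the element $Rh$ is as required.
\end{proof}

In particular, all twisted derived categories of $M$ are Calabi--Yau of dimension $2n$.

\subsection{Tautological functors}
\label{section-def-tautological}

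\begin{defn}
For $k\geq0$ define $G_k\colon D(M,\alpha^k)\to\Sym^k\A$ to be the pushforward along the small diagonal $M\to M^k$, with the trivial linearisation, followed by $R^{\otimes k}$. Let $F_k$ be the left adjoint of $G_k$, and let $L_k\simeq G_k[2n-2k]$ be the left adjoint of $F_k$.
\end{defn}

The functor $F_k$ applies $F^{\otimes k}$, restricts to the small diagonal, and takes coinvariants. The kernels of $F_kG_k$ and $F_kL_k$ are therefore
$$\K_k=\Sym^k\K=\Lambda^kV[k]\qquad\text{and}\qquad\cQ_k=\K_k[2n-2k].$$
The complex $\K_k$ lies in degrees $\leq0$. We have $\cH^0(\K_k)=\cO_\Delta$ for $k\geq1$, and $\K_0=\cO_X$. Furthermore, $G_k\cO_m=U_m^{\boxtimes k}$ and
\begin{equation}
\label{eqn-ext-sym}
\Ext^*(G_k\cO_m,G_k\cO_{m'})=
\begin{cases}
\Lambda^k\Ext^1(U_m,U_{m'})[-k] & m\neq m',\\
A_k & m=m'.
\end{cases}
\end{equation}
The differential of the small diagonal is the diagonal embedding of $T=T_mM$. Thus $G_k$ acts on $\Ext^*(\cO_m,\cO_m)=\Lambda^*T$ as the Abel--Jacobi pullback of \S\ref{section-curves}.

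\subsection{Morphisms supported on the diagonal}

\begin{lemma}[Support Lemma]
\label{lemma-support}
Let $\cP$ be a complex in degrees $\leq0$ on $X$ with the same twisting as $\cQ_l$, and let $\cE$ be a vector bundle on $X$. The restriction map
$$\Hom_X(\cP,\cQ_l\otimes\cE[j])\to\Hom_{X^\circ}(\cP,\cQ_l\otimes\cE[j])$$
is injective for $j\leq-1$ and bijective for $j\leq-2$. If $j=0$ and $l\geq1$, then each element of its kernel factors as
$$\cP\to\cH^0(\cP)\to\cO_\Delta\otimes\cE\xrightarrow{\eta\otimes1}\cQ_l\otimes\cE.$$
\end{lemma}
\begin{proof}
As $F_lL_l$ is left adjoint to $F_lG_l$, we have $\cQ_l\simeq(\K_l^t)^\vee[2n]$, where $t$ denotes the transposition. The local cohomology of $\cO_X$ along $\Delta$ is concentrated in degree $2n$. Thus the local cohomology complex of $\cQ_l$ is
$$Z=R\cH om\bigl(\K_l^t,\cH^{2n}_\Delta(\cO_X)\bigr),$$
and it lies in degrees $\geq0$. Hence $\Hom(\cP,Z\otimes\cE[j])$ vanishes for $j<0$ and equals $\Hom(\cH^0\cP,\cH^0Z\otimes\cE)$ for $j=0$. The first assertion follows from the long exact sequence of local cohomology.

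For $l\geq1$ we have
$$\cH^0Z=\cH om\bigl(\cO_\Delta,\cH^{2n}_\Delta(\cO_X)\bigr)=\cE xt^{2n}(\cO_\Delta,\cO_X)\simeq\cO_\Delta.$$
The unit $\eta$ is a non-zero element of $\Hom(\cO_\Delta,\cQ_l)=\Hom(\cO_\Delta,\cH^0Z)\simeq\CC$. So it identifies $\cO_\Delta$ with $\cH^0Z$, whence the second assertion.
\end{proof}

\section{The universal functor}
\label{section-universal}

\begin{prps}
\label{prps-cayley-hamilton}
There exist homogeneous $z_i\in H^*(M,\cO_M)$ and $g_i\in\Hom^*(R,L)$ such that
$$\eta\circ\varepsilon=\sum_ip_2^*z_i\cdot Fg_i\qquad\text{in }\Hom(FR,FL).$$
\end{prps}
\begin{proof}
Let $\Omega_1=p_1^*\Omega_M$. Precomposing $FR$ with the universal Atiyah class of $M$ gives a morphism $a\colon V\to V\otimes\Omega_1[1]$. Up to sign, it is the component of the Atiyah class of $V$ along the first factor. We regard $a$ as an endomorphism of $V$ in the symmetric monoidal category of twisted perfect complexes on $X$ with the morphism spaces $\bigoplus_j\Hom(-,-\otimes\Lambda^j\Omega_1[j])$. Let $P_j=\tr(a^j)$, and define $c_j\in H^j(X,\Lambda^j\Omega_1)$ by $c_0=1$ and Newton's identities
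$$jc_j=\sum_{i=1}^j(-1)^{i-1}c_{j-i}P_i.$$
Up to a non-zero constant, $c_j$ is the image of the Chern class $c_j(V)\in H^j(X,\Omega^j_X)$. Set
$$\chi=\sum_{i=0}^N(-1)^ic_{N-i}\,a^i\ \in\ \Hom(V,V\otimes\Lambda^N\Omega_1[N])=\Hom(\K,\cQ_1\otimes\Lambda^N\Omega_1).$$

\emph{Step 1: $\chi$ vanishes on $X^\circ$.} This is the Cayley--Hamilton identity, with its usual proof via traces \cite{Pro}. Compose $1\otimes a^{\otimes N}$ with the antisymmetriser $\sum_\pi\operatorname{sgn}(\pi)\pi$ of $V^{\otimes(N+1)}$ and take the trace over the last $N$ factors. There are $N!/(N-i)!$ cycles of length $i+1$ through the first index. The permutations containing a given one contribute $(-1)^i(N-i)!\,c_{N-i}a^i$. So the result is $N!\,\chi$. On $X^\circ$ the antisymmetriser is zero, as there $V$ is a bundle of rank $N$.

\emph{Step 2: $\chi\neq0$.} Since $N$ is even, Newton's identity for $j=2n$ reads
$$\tr(\chi a^2)=c_{2n-1}P_1-2n\,c_{2n}.$$
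The class $c_{2n-1}(V)$ vanishes on $X^\circ$, and hence on $X$, since $\Delta$ has codimension $2n$.

For $c_{2n}(V)$ we use \cite[Lemma 4]{Mar}. It concerns a complex of vector bundles in degrees $-1,0,1$ of rank $2n-2$, such that $\cH^{-1}$ vanishes and $\cH^1$ of both the complex and its dual are line bundles on the same smooth subvariety of codimension $2n$. It states that $c_{2n}$ of the complex is the class of this subvariety. By Prop.~\ref{prps-kernel} this gives $c_{2n}(V)=[\Delta]$ if $\alpha$ is trivial. In general, we pull back to a product of Brauer--Severi varieties, which is injective on cohomology. There $V$ becomes an untwisted complex tensored with a twisted line bundle. Such tensoring does not change $c_{2n}$, since the rank is $2n-2$ and $c_{2n-1}=0$. So again $c_{2n}(V)=[\Delta]$.

Thus $c_{2n}$ restricts on $M\times\{m\}$ to a non-zero multiple of the class of a point. Hence $\tr(\chi a^2)\neq0$.

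\emph{Step 3.} By the Support Lemma, $\chi=(\eta\otimes1)\circ\Delta_*s\circ\varepsilon$ for some $s\in H^0(M,\Omega_M^N)$, and $s\neq0$ by Step 2. By the Bochner principle \cite{Bea}, $s$ is parallel for a Ricci-flat K\"ahler metric. Its metric dual is then parallel, hence holomorphic. So there is $\nu\in H^0(M,\Lambda^NT_M)$ with $\langle s,\nu\rangle=1$, and
$$\eta\circ\varepsilon=\langle\chi,p_1^*\nu\rangle.$$
By the K\"unneth formula, each $c_{N-i}$ is a sum of terms $p_2^*z\cdot p_1^*y$ with $z\in H^*(M,\cO_M)$ and $y\in H^*(M,\Omega_M^{N-i})$. Multiply the $i$-th power of the universal Atiyah class by $y$ and contract with $\nu$. This gives a class $h\in\HH^*(D(M,\alpha))$, and $\langle p_1^*y\cdot a^i,p_1^*\nu\rangle=\pm FRh$. Since $L\simeq R[N]$, the assertion follows.
\end{proof}

\begin{theorem}
\label{theorem-universal}
Let $M$ be a compact moduli space in $\A$.
\begin{enumerate}
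\item The functor $RF$ is scalar, and the $\HH^*(\A)$-module $\End^*(F)$ is free and generated by the image of $H^*(M,\cO_M)$. Thus $RF\simeq\id\otimes W$, where $W=\End^*(F)/\mm\End^*(F)$ is a quotient algebra of $H^*(M,\cO_M)$.
\item $\dim W^i=\dim W^{2n-2-i}$ for all $i$.
\item If $M$ is irreducible holomorphic symplectic and $z$ spans $H^2(M,\cO_M)$, then $1,z,\dots,z^{n-1}$ is a basis of $\End^*(F)$ over $\HH^*(\A)$, and $F$ is a $\PP^{n-1}$-functor.
\end{enumerate}
\end{theorem}
\begin{proof}
(1): By Prop.~\ref{prps-cayley-hamilton} and the Rotation Lemma, the identity morphism of $RF$ equals $\sum\pm u_{z_i}\circ t_{g_i}$. So $(u_{z_i})\colon\bigoplus\id[-\deg z_i]\to RF$ is a split epimorphism. The rest follows by \S\ref{section-adjunctions}.

(2): The left adjoint of $RF$ is $LF\simeq RF[2n-2]$, while the left adjoint of $\id\otimes W$ is $\id\otimes W^\vee$.

(3): We have $H^*(M,\cO_M)=\CC[z]/z^{n+1}$. Its only non-zero graded quotient which satisfies (2) is $\CC[z]/z^n$. Thus $1,z,\dots,z^{n-1}$ is a basis. Hence the morphism $(u_{z^i})_{i<n}$ of scalar functors is an isomorphism.
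\end{proof}

\begin{cor}
\label{cor-omega}
There is a class $\omega\in\HH^2(\A)$ which is non-zero on every $U_m$.
\end{cor}
\begin{proof}
By Theorem \ref{theorem-universal}(1) the module $\End^*(R)$ is generated over $\HH^*(\A)$ by $H^*(M,\cO_M)$. The classes in $H^{>0}(M,\cO_M)$ act by zero on each $\cO_m$. Now apply Prop.~\ref{prps-kernel}(4).
\end{proof}

We fix such $\omega$, and take $\omega(U_m)$ as the point class in $\Ext^*(U_m,U_m)$. Then $\omega_k\in\HH^2(\Sym^k\A)$ acts on $G_k\cO_m$ by the element $\xi\in A_k$.

\section{Tautological functors as $\PP$-functors}
\label{section-tautological}

\subsection{Large symmetric powers}

\begin{theorem}
\label{theorem-large}
Let $M$ be any compact moduli space in $\A$ and let $k\geq n$. Then $G_k$ is a $\PP^{k-n}$-functor if and only if $k\geq2n-1$.
\end{theorem}
\begin{proof}
Let $G_k^R$ be the right adjoint of $G_k$. If $k\leq2n-2$, then \eqref{eqn-ext-sym} is non-zero for $m\neq m'$. So the kernel of $G_k^RG_k$ is not supported on the diagonal.

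Let $k\geq2n-1$ and $x=\omega_kG_k$. Consider the morphism
$$(u_{x^i})\colon\bigoplus_{i=0}^{k-n}\id[-2i]\to G_k^RG_k.$$
A morphism of kernels is invertible if it becomes so after we evaluate on any $\cO_{m'}$ and apply any $\Hom^*(\cO_m,-)$. For $m\neq m'$ both sides then vanish, as $k>N$. For $m=m'$ we obtain the map
$$\bigoplus_{i=0}^{k-n}\Lambda^*T[-2i]\to A_k,\qquad(\phi_i)\mapsto\sum\xi^i\phi_i.$$
It is bijective by (C2).
\end{proof}

\subsection{A nil-Hecke relation}
\label{section-nilhecke}

For the rest of \S\ref{section-tautological} and in \S\ref{section-equivalence} we assume that $\A$ is a K3 category and $M$ is of $K3^{[n]}$-type. In this subsection $n\geq2$ and $0\leq k\leq n-1$, and we set $l=2n-2-k$. Thus $l\geq k$ and $l\geq1$.

Compose the duality $(-)^\vee[2n]$ on $M$ with the opposite functor of $R$. This gives a functor $D(M,\alpha^{-1})\to\Aopp$ which sends $\cO_m$ to $U_m$. It makes $M$ a compact moduli space in $\Aopp$, and we call it the \emph{dual family}. The right adjoint of $R$ is $F[2n-2]$, so by Grothendieck duality the complex $V$ of the dual family is $V^\vee$. Let $w=F\omega R\in\Ext^2(V,V)$. Viewed as a class $\omega'\in\HH^2(\Aopp)$, the class $\omega$ acts on $V^\vee$ by the transpose $w^\vee$.

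We have $H^1(M,\cO_M)=0$, and $\det V$ is trivial on $\Delta$ by Prop.~\ref{prps-kernel}(3). Hence $\det V\simeq\mathcal{L}^{-1}\boxtimes\mathcal{L}$ for an $\alpha^N$-twisted line bundle $\mathcal{L}$. Tensoring with $\mathcal{L}$ identifies $D(M,\alpha^{-l})$ with $D(M,\alpha^k)$. The $l$-th tautological functors of the dual family thus become
$$F'\colon\Sym^l\Aopp\to D(M,\alpha^k),\qquad G'\colon D(M,\alpha^k)\to\Sym^l\Aopp.$$
Let $L'$ be the left adjoint of $F'$. The kernels of $F'G'$ and $F'L'$ are
$$\K'=\Lambda^lV^\vee\otimes\det V[l]\qquad\text{and}\qquad\cQ'=\K'[2n-2l].$$
The Support Lemma applies to $\cQ'$, being that for the dual family tensored with $\det V$.

By the K\"unneth formula, $\tr(w)=p_1^*z_1+p_2^*z_2$ with $z_1,z_2\in H^2(M,\cO_M)$. In the algebra $E=\End^*(G_kF')$ define
$$x=\omega_k-z_2,\qquad y=z_1-\omega'_l.$$
The elements $\omega_k$ and $\omega'_l$ are central in $E$, so $x$ and $y$ commute.

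\begin{prps}
\label{prps-nilhecke}
There exists $\tau\in E^{-2}$ such that
\begin{equation}
\label{eqn-nilhecke}
\tau^2=0,\qquad x\tau-\tau y=1.
\end{equation}
The morphism $\rho=\rot(\tau)\colon\K_k\to\cQ'[-2]$ is a split monomorphism, and is invertible on $X^\circ$. Moreover, $z_2\neq0$.
\end{prps}
\begin{proof}
We have $\cQ'[-2]=\Lambda^lV^\vee\otimes\det V[k]$. On $X^\circ$ the wedge product identifies this with $\K_k=\Lambda^kV[k]$. By the Support Lemma with $j=-2$, this isomorphism extends to $\rho\colon\K_k\to\cQ'[-2]$. Its inverse is a shift of a morphism $\K'\to\cQ_k[-2]$ on $X^\circ$, so it also extends. The composition of the two extensions lies in $\Hom(\K_k,\cQ_k[2k-2n])$ and is the identity on $X^\circ$. As $k<n$, it is the identity. Thus $\rho$ is a split monomorphism.

Let $\tau=\rot^{-1}(\rho)$. The space $E^{-4}\simeq\Hom(\K_k,\cQ'[-4])$ injects into $\Ext^{-2}$ between two vector bundles on $X^\circ$. So it is zero, and $\tau^2=0$.

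The class $\omega_k$ acts on $\Lambda^kV$ by the derivation extending $w$, and $\omega'_l$ acts on $\Lambda^lV^\vee$ by the derivation extending $w^\vee$. On $X^\circ$ the wedge product $\Lambda^kV\otimes\Lambda^lV\to\det V$ takes the sum of the two derivations extending $w$ to $\tr(w)$. By the Rotation Lemma,
$$\rot(x\tau-\tau y)=\rho\circ\omega_k+\omega'_l\circ\rho-\tr(w)\rho,$$
and we have just seen that this vanishes on $X^\circ$. The space $\Hom(\K_k,\cO_\Delta)$ is spanned by $\varepsilon$. So by the Support Lemma this morphism is $c\,\eta\circ\varepsilon$ for some $c\in\CC$. That is, $x\tau-\tau y=c$.

Suppose that $c=0$. Evaluate $\rho$ on $\cO_m$ and apply $\Hom^*(-,\cO_m)$. By \eqref{eqn-ext-sym} we obtain a $\Lambda^*T$-linear map
$$\rho^*\colon A_l\to A_k$$
of degree $k-l$. It is surjective, because $\rho$ splits. As $z_1$ and $z_2$ act on $\cO_m$ by zero, the assumption $c=0$ gives
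$$\rho^*(\xi f)=-\xi\rho^*(f)\qquad\text{for all }f\in A_l.$$
By (C1) and surjectivity we must have $\rho^*(1)\neq0$. This is impossible if $l>k$.

Let $l=k$, so that $\rho^*(1)$ is a non-zero scalar. The duality on $M$ acts by $-1$ on $\Ext^1(\cO_m,\cO_m)$ and trivially on $\Ext^2(\cO_m,\cO_m)$. Thus (C4) holds in the source and in the target of $\rho^*$ with the same form $\sigma$. Applying $\rho^*$ to it in the source gives $\xi^{k-1}\phi=-\sigma(\phi)\xi^k$ in the target, a contradiction.

Hence $c\neq0$, and we rescale $\tau$ to have $c=1$. Finally, if $z_2=0$, then $x$ is central and $\tau(x-y)=1$. This contradicts $\tau^2=0$, since $\tau\neq0$.
\end{proof}

\subsection{The endomorphism algebra of $G_k$}

Write $B=\HH^*(\Sym^k\A)$ and let $z$ span $H^2(M,\cO_M)$.

\begin{prps}
\label{prps-count}
Let $0\leq k\leq n$. The elements $1,z,\dots,z^{n-k}$ of $\End^*(G_k)$ are linearly independent over $B$. They form a basis if and only if $2k\leq n+1$.
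\end{prps}
\begin{proof}
By adjunction, $\End^*(G_k)=\Hom^*(\Delta^*\K_k,\cO_M)$. By Prop.~\ref{prps-kernel}(3), the cohomology of $\Delta^*\K_k$ is the graded bundle $\Sym^k(\cO_M\oplus\Omega_M[1]\oplus\cO_M[2])$. Restriction to its lowest term $\cO_M[2k]$ is an $H^*(M,\cO_M)$-linear map
$$\lambda_k\colon\End^j(G_k)\to H^{j-2k}(M,\cO_M).$$
It is bijective in the top degree $j=2n+2k$. For even $b\in\HH^*(\A)$, the morphism $\Delta^*\K_k\to\cO_M[k\deg b]$ given by $b^{\otimes k}$ is the $k$-th symmetric power of the one given by $b$. Hence $\lambda_k(b^{\otimes k})=\lambda_1(b)^k$.

Let $b$ span $\HH^4(\A)$. By Theorem \ref{theorem-universal}(3), $bz^{n-1}\neq0$ in $\End^{2n+2}(R)$. So $\lambda_1(b)$ is a non-zero multiple of $z$. Then $\lambda_k(b^{\otimes k}z^{n-k})$ is a non-zero multiple of $z^n$. Therefore
$$B^{4k}\cdot z^i\neq0\qquad\text{for }i\leq n-k.$$
Suppose $\sum_{i\leq r}b_iz^i=0$ is a homogeneous relation with $r\leq n-k$ and $b_r\neq0$. Choose a homogeneous $b'$ such that $b'b_r$ spans $B^{4k}$. Then $b'b_i=0$ for $i<r$ by degree, so $B^{4k}z^r=0$. This contradiction proves the independence.

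It remains to compute $d(n,k)=\dim\End^*(G_k)$. For $i\leq k$, the bundle $\Omega^i_M\simeq\Lambda^iT_M$ occurs $k-i+1$ times in the cohomology of $\Delta^*\K_k$, in degrees of the same parity as $i$. As $M$ has no odd cohomology, the spectral sequence computing $\Hom^*(\Delta^*\K_k,\cO_M)$ lies in even total degrees and degenerates. Thus
$$d(n,k)=\sum_{i\leq k}(k-i+1)\,h_n^i,\qquad h_n^i=\sum_jh^{i,j}(M).$$
By \cite{GS} the Hodge numbers of the manifolds of $K3^{[n]}$-type satisfy
$$\sum_{n,i}h_n^i\,u^{i-n}q^n=\prod_{m\geq1}(1-uq^m)^{-2}(1-q^m)^{-20}(1-u^{-1}q^m)^{-2}.$$
So $\sum d(n,k)u^{k-n+1}q^n$ is this product times $u/(1-u)^2$. This is the series studied by Kawai and Yoshioka \cite{KY}. To expand it, recall Kronecker's identity \cite[Ch.~VIII]{Wei}:
\begin{multline*}
\frac{1-uv}{(1-u)(1-v)}\prod_{m\geq1}\frac{(1-q^m)^2(1-uvq^m)(1-q^m/uv)}{(1-uq^m)(1-q^m/u)(1-vq^m)(1-q^m/v)}\\
=\frac{1-uv}{(1-u)(1-v)}+\sum_{s,t\geq1}(u^sv^t-u^{-t}v^{-s})q^{st}.
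\end{multline*}
Dividing by $uv-1$ and letting $v\to u^{-1}$ gives
$$\frac{u}{(1-u)^2}\prod_{m\geq1}\frac{(1-q^m)^4}{(1-uq^m)^2(1-u^{-1}q^m)^2}=\sum_{s\geq1,\,t\geq0}(s+t)\,u^{s-t}q^{st}.$$
We multiply by $\prod(1-q^m)^{-24}$ and take the coefficient of $u^{k-n+1}q^n$:
\begin{align*}
d(n,k)&=\sum_{s\geq1}(n-k+2s-1)\;e\bigl(n-s(n-k+s-1)\bigr)\\
&=(n-k+1)\,e(k)+(n-k+3)\,e(2k-n-2)+\cdots.
\end{align*}
The arguments of $e$ decrease with $s$, and $\dim B=e(k)$. Hence $d(n,k)=(n-k+1)\dim B$ if and only if $2k-n-2<0$.
\end{proof}

\subsection{Small symmetric powers}

\begin{theorem}
\label{theorem-small}
Let $0\leq k\leq n$. Then $F_k$ is a $\PP^{n-k}$-functor if and only if $2k\leq n+1$. In this case $(u_{z^i})\colon\bigoplus_{i=0}^{n-k}\id[-2i]\to G_kF_k$ is an isomorphism.
\end{theorem}
\begin{proof}
If $F_k$ is a $\PP^{n-k}$-functor, then $\dim\End^*(F_k)=(n-k+1)\dim B$. So $2k\leq n+1$ by Prop.~\ref{prps-count}.

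Conversely, let $2k\leq n+1$. For $k=0$ we have $G_0F_0=H^*(M,\cO_M)$, and $k=1$ is Theorem \ref{theorem-universal}. So let $k\geq2$. Then $k\leq n-1$, we are in the setting of \S\ref{section-nilhecke}, and we can take $z=z_2$.

By Prop.~\ref{prps-count} the element $x=\omega_k-z$ of $\End^2(G_k)$ is a root of a monic homogeneous polynomial $f\in B[t]$ of degree $n-k+1$. The same is then true of $x$ in $E$, where the coefficients of $f$ are central. Let $\partial f(s,t)=(f(s)-f(t))/(s-t)$. By induction, \eqref{eqn-nilhecke} gives $x^j\tau-\tau y^j=\sum_{i<j}x^iy^{j-1-i}$. Therefore
$$\partial f(x,y)=f(x)\tau-\tau f(y)=-\tau f(y),$$
and so
\begin{equation}
\label{eqn-demazure}
\tau\,\partial f(x,y)=0.
\end{equation}

Let $B$ act on $\K_k$ between $F_k$ and $G_k$. Set $x_i=\omega_k-p_i^*z\in\End^2(\K_k)$ for $i=1,2$. Under rotation, right multiplication by $x$ becomes precomposition with $x_1$. Right multiplication by $y$ becomes postcomposition with $p_1^*z_1-\omega'_l$. On $X^\circ$ the relation \eqref{eqn-nilhecke} reads
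$$(p_1^*z_1-\omega'_l)\circ\rho=\rho\circ x_2.$$
Thus \eqref{eqn-demazure} gives $\rho\circ\partial f(x_1,x_2)=0$ on $X^\circ$. There $\rho$ is invertible, so $\partial f(x_1,x_2)\in\Hom(\K_k,\cQ_k)$ vanishes on $X^\circ$. By the Support Lemma,
$$\partial f(x_1,x_2)=c\,\eta\circ\varepsilon\qquad\text{for some }c\in\CC.$$
Expand the left-hand side as $\sum_{i=0}^{n-k}p_2^*z^i\cdot F_kg_i$ with $g_i\in\Hom^*(G_k,L_k)$. Since $f$ is monic, $g_{n-k}$ is an isomorphism. Rotating back, we obtain
\begin{equation}
\label{eqn-identity-decomposition}
\sum_{i=0}^{n-k}\pm u_{z^i}\circ t_{g_i}=c\qquad\text{in }\End(G_kF_k).
\end{equation}

We claim that $c\neq0$. The morphism $t_{g_{n-k}}$ is an adjunction counit, so it is non-zero. By Serre duality for bimodules there is $\phi\in\Hom^*(\id,G_kF_k)$ with $t_{g_{n-k}}\circ\phi\neq0$. If $c=0$, then composing \eqref{eqn-identity-decomposition} with $\phi$ gives a non-trivial $B$-linear relation between $1,z,\dots,z^{n-k}$. This contradicts Prop.~\ref{prps-count}.

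Hence $G_kF_k$ is scalar. The morphism $(u_{z^i})$ is bijective on $\Hom^*(\id,-)$ by Prop.~\ref{prps-count}, so it is an isomorphism.
\end{proof}

\section{The equivalence with the $n$-th symmetric power}
\label{section-equivalence}

\begin{theorem}
\label{theorem-equivalence}
Let $\A$ be a K3 category and let $M$ be a compact moduli space in $\A$ of $K3^{[n]}$-type with $n\leq5$. Then $D(M,\alpha^n)\simeq\Sym^n\A$.
\end{theorem}
\begin{proof}
For $n=1$ the functor $R$ is an equivalence by Theorems \ref{theorem-universal} and \ref{theorem-large}. Let $n\geq2$, and use the notation of \S\ref{section-nilhecke} with $k=n-2$, $l=n$ and $z=z_2$. We construct an equivalence
$$\Psi\colon D(M,\alpha^{-n})\simeq D(M,\alpha^k)\to\Sym^n\Aopp.$$
The theorem follows by applying this to the dual family. Since $n\leq5$, we have $2k\leq n+1$. So by Theorem \ref{theorem-small}
\begin{equation}
\label{eqn-P2}
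(u_1,u_z,u_{z^2})\colon\id\oplus\id[-2]\oplus\id[-4]\xrightarrow{\ \sim\ }G_kF_k.
\end{equation}
The source and the target of $G'$ have the same dimension, so $F'$ is both its left and its right adjoint.

\emph{Step 1: the functor $F'G'$.} By Prop.~\ref{prps-nilhecke} we have $\K'\simeq\K_k[2]\oplus\mathcal{N}$ with $\mathcal{N}$ supported on $\Delta$. The counit $\K'\to\cO_\Delta$ vanishes on $\K_k[2]$ for degree reasons. On the fibres over $\Delta$ it is dual to $\Lambda^*T\to A_n$. By (C3) it restricts to an isomorphism $\mathcal{N}\to\cO_\Delta$. Thus
\begin{equation}
\label{eqn-commutator}
F'G'\simeq\id\oplus F_kG_k[2],
\end{equation}
and the counit is the first projection. In particular, $\End^*(F_k)\to\End^*(G'F_k)$ is a split monomorphism of $B$-modules.

\emph{Step 2: the functor $G'F_k$.} It is left adjoint to $G_kF'$. So by \eqref{eqn-nilhecke} its endomorphism algebra contains an element $\tau$ with $\tau^2=0$ and $\tau x-y\tau=1$. Then $\tau x\tau=\tau$, and $\tau x$ is an idempotent. Let $\iota\colon Q\to G'F_k$ be its image.

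We have $\tau\iota=0$ and $\tau z\iota=-\iota$. It follows that
\begin{equation}
\label{eqn-divided}
(\iota,z\iota)\colon Q\oplus Q[-2]\to G'F_k
\end{equation}
is a monomorphism. The morphism $\tau$ factors through $\iota$. The morphism $y\iota$ factors through \eqref{eqn-divided}, since $y$ is a multiple of $z$ plus a central element. Hence $1=\tau x-y\tau$ factors through \eqref{eqn-divided}, which is therefore an isomorphism.

Let $Q^R$ be the right adjoint of $Q$ and let $P=1+q^2+q^4$. By \eqref{eqn-P2} and \eqref{eqn-commutator} the functor $G_kF'G'F_k$ is scalar, with the Poincar\'e polynomial
$$P+q^{-2}P^2=(1+q^2)(1+q^{-2})P.$$
Comparing with \eqref{eqn-divided} we get $Q^RQ\simeq\id\oplus\id[-2]\oplus\id[-4]$. So $\End^*(Q)$ is a free $B$-module with generators in degrees $0,2,4$.

Below $\equiv$ denotes congruence modulo the maximal ideal $\mm$ of $B$. We claim that if $g\in\End^2(Q)$ and $g\not\equiv0$, then $1,g,g^2$ is a basis. Indeed, let $b$ span $B^{4k}$, so that $bg\neq0$. By Serre duality in dimension $2k+2n=4k+4$ there is $g'\in\End^2(Q)$ with $bg'g\neq0$. As $b\mm=0$, we have $g'g\not\equiv0$. But $g'$ is congruent to a multiple of $g$, so $g^2\not\equiv0$.

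\emph{Step 3: the functor $\Psi$ on the image of $F_k$.} Define
$$\Psi=\cone\bigl(QG_k\xrightarrow{\iota G_k}G'F_kG_k\xrightarrow{G'\varepsilon}G'\bigr).$$
By \eqref{eqn-P2}, $\Psi F_k$ is the cone of
$$(\iota,z\iota,z^2\iota)\colon QG_kF_k\simeq Q\oplus Q[-2]\oplus Q[-4]\to G'F_k.$$
By \eqref{eqn-divided} this is a split epimorphism, and $z^2\iota=z\iota g_1+\iota g_2$ for unique $g_i\in\End^{2i}(Q)$. Its kernel is
$$\kappa=(-g_2,-g_1,1)\colon Q[-4]\to QG_kF_k.$$
Hence $\Psi F_k\simeq Q[-3]$.

Let $g\in\End^2(Q)$ be the endomorphism of $\Psi F_k$ induced by $z\in\End^2(F_k)$. On $QG_kF_k$ the class $z$ acts by multiplication in the basis $1,z,z^2$, and $z^3\equiv0$. Therefore
$$\kappa g=z\kappa\equiv(0,-g_2,-g_1).$$
This gives $g\equiv-g_1$ and $g_2\equiv-g_1^2$. If $g\equiv0$, then $g_1\equiv g_2\equiv0$, and so $z^2\equiv0$ in $\End^*(G'F_k)$. This contradicts Step 1, as $z^2\not\equiv0$ in $\End^*(F_k)$.

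By Step 2, the map $\End^*(F_k)\to\End^*(\Psi F_k)$ thus takes the basis $1,z,z^2$ to a basis. So the unit of $\Psi$ induces an isomorphism of scalar functors $G_kF_k\to(\Psi F_k)^R\,\Psi F_k$. In other words, $\Psi$ is fully faithful on the objects $F_kA$.

\emph{Step 4: conclusion.} The objects $F_kA$ together with the objects $Y$ satisfying $G_kY=0$ form a spanning class. For such $Y$ we have $\Psi Y\simeq G'Y$, and the counit $F'G'Y\to Y$ is invertible by \eqref{eqn-commutator}. So $\Psi$ is fully faithful on them. Moreover,
$$\Hom^*(G'Y,G'F_kA)=\Hom^*(Y,F_kA)=0,$$
as the latter is Serre dual to $\Hom^*(F_kA,Y)=0$. Since $\Psi F_kA$ is a shift of a summand of $G'F_kA$, we get $\Hom^*(\Psi Y,\Psi F_kA)=0$. By Serre duality the same holds in the other order.

By \cite[Theorem 2.3]{Bri} the functor $\Psi$ is fully faithful. Its image is admissible in a Calabi--Yau category, so it is an orthogonal direct summand. As $\HH^0(\Sym^n\Aopp)=\CC$, it is everything.
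\end{proof}

\noindent\textbf{NB:} The assumption $n\leq5$ was used only in \eqref{eqn-P2}. For $n\geq6$ this isomorphism fails by Theorem \ref{theorem-small}, and we expect a longer complex to be needed.

\section{Geometric applications}
\label{section-examples}

Let $\A$ be the derived category of a twisted projective K3 surface, or the Kuznetsov component of a smooth cubic fourfold or Gushel--Mukai fourfold. It is a K3 category. Let $v$ be a primitive Mukai vector with $v^2=2n-2\geq0$, and take a $v$-generic stability condition in the distinguished component. The moduli space $M$ of stable objects of class $v$ is then a smooth projective variety of $K3^{[n]}$-type with a twisted universal family, see \cite{BM}, \cite{BLMNPS} and \cite{PPZ}, respectively.

Stable objects of the same phase satisfy the condition on $\Ext^{\leq0}$ in Definition \ref{defn-moduli}, and $T_mM=\Ext^1(U_m,U_m)$. So $M$ is a compact moduli space in $\A$, and all our theorems apply. The same holds for moduli of Gieseker stable sheaves. If $F$ is the transform whose kernel is a universal sheaf $\mathcal{U}$, as in \cite{Add}, then $U_m=\mathcal{U}_m^\vee[2]$, and the conditions of Definition \ref{defn-moduli} are preserved by dualisation.

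\begin{cor}
For any $\A$ and $M$ as above with $n\geq2$, the universal functor $F\colon\A\to D(M,\alpha)$ is a $\PP^{n-1}$-functor. Its $\PP$-twist is not a composition of shifts, automorphisms and line bundle twists. The complex $\K$ satisfies $\Ext^1(\K,\K)=0$.
\end{cor}
\begin{proof}
The first assertion is Theorem \ref{theorem-universal}. By \eqref{eqn-twist} and Prop.~\ref{prps-kernel}(1), away from $m$ the twist of $\cO_m$ has two cohomology sheaves of rank $2n-2$. So it is not a shift of a skyscraper sheaf. Finally,
$$\End^*(FR)\simeq\Hom^*(R,RFR)\simeq\HH^*(\A)\otimes W\otimes W$$
lies in even degrees.
\end{proof}

\begin{cor}
Let $Y$ be any smooth cubic fourfold not containing a plane, let $\A$ be its Kuznetsov component, and let $Z$ be its Lehn--Lehn--Sorger--van Straten eightfold. There is a Brauer class $\alpha$ on $Z$ for which we have:
\begin{enumerate}
\item a $\PP^3$-functor $\A\to D(Z,\alpha)$ and a $\PP^2$-functor $\Sym^2\A\to D(Z,\alpha^2)$,
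\item an equivalence $D(Z,\alpha^4)\simeq\Sym^4\A$,
\item a $\PP^{k-4}$-functor $D(Z,\alpha^k)\to\Sym^k\A$ for each $k\geq7$.
\end{enumerate}
\end{cor}
\begin{proof}
By \cite{LPZ} the variety $Z$ is a moduli space as above with $n=4$.
\end{proof}

\begin{cor}
Let $M$ be a $2n$-dimensional moduli space as above on an untwisted K3 surface $S$. Then there are $\PP^{n-k}$-functors $D(S^{[k]})\to D(M,\alpha^k)$ for $2k\leq n+1$, and $\PP^{k-n}$-functors $D(M,\alpha^k)\to D(S^{[k]})$ for $k\geq2n-1$.
\end{cor}
\begin{proof}
We have $\Sym^kD(S)\simeq D(S^{[k]})$ by \cite{BKR} and \cite{Hai}.
\end{proof}

\end{document}
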